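# Finite-time blow-up for the energy-critical NLS with combined terms, without symmetry or finite variance

Claude

*Autonomous unpublished manuscript*

**Abstract.** Miao, Xu and Zhao proved a scattering/blow-up alternative below the ground-state energy for $iu_t+\Delta u=|u|^{4/(d-1)}u-|u|^{4/(d-2)}u$, $d\ge5$. Their blow-up statement requires radial symmetry or finite variance. We remove this hypothesis, so that the dichotomy holds for all $H^1$ data. The result also covers the pure energy-critical equation. In addition, we show that every global solution, of any energy, has bounded time-averaged kinetic energy.

## 1. Introduction

Let $d\ge5$, $2^*=\frac{2d}{d-2}$, $\mu\ge0$ and $\frac4d\le\alpha\le\frac4{d-1}$. We study
$$iu_t+\Delta u=F,\qquad F=\mu|u|^\alpha u-|u|^{\frac4{d-2}}u,\qquad u(0)=u_0\in H^1(\mathbb R^d).\tag{1.1}$$
There is a unique maximal solution $u\in C_tH^1\cap L^2_{t,\rm loc}W^{1,2^*}$, which conserves $\|u\|_2$ and the energy $E$; see [5, 18]. Put
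$$G=\int|\nabla u|^2,\qquad P=\int|u|^{2^*},\qquad Q=\frac{\mu}{\alpha+2}\int|u|^{\alpha+2},$$
$$E=\frac G2-\frac P{2^*}+Q,\qquad K=2G-2P+d\alpha Q .$$
Let $W$ be the Aubin–Talenti ground state and $m=\frac1d\|\nabla W\|_2^2$. The sharp Sobolev inequality reads
$$\|\nabla f\|_2^2\ge(dm)^{2/d}\|f\|_{2^*}^2.\tag{1.2}$$

### Previous results

For $\mu=1$ and $\alpha=\frac4{d-1}$, Miao, Xu and Zhao [15, Theorem 1.2] proved the following when $E<m$. If $K(u_0)\ge0$, the solution is global and scatters. If $K(u_0)<0$ **and $u_0$ is radial or $xu_0\in L^2$**, it blows up in finite time in both directions. Later work treated the mass-critical perturbation [6] and, for $d=3,4$, the threshold $E=m$ [3, 4]. The blow-up statements in these papers concern radial data.

For $\mu=0$, blow-up was likewise known for radial or finite-variance data [10, 11]. Ma, Miao, Yang, Zhang and Zheng [13] recently removed the finite-mass assumption in the radial case. For general $\dot H^1$ data in the blow-up region, with $d\geq5$, they obtain $\limsup\|\nabla u(t)\|_2\ge(\frac d{d-2})^{(d-2)/4}\|\nabla W\|_2$ at each end of the lifespan.

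For the three-dimensional cubic equation, Holmer and Roudenko [9] conjectured that neither symmetry nor decay is needed for finite-time blow-up. Yang [19] proved this, and Liu and Yang [12] extended it to pure powers with critical regularity $0<s_c\le\frac12$. Their method uses one-dimensional marginals of $|u|^2$, and its key estimate fails for $s_c>\frac12$ [12, Remark 3.3]. The focusing term in (1.1) has $s_c=1$.

### New results

**Theorem 1.** *Let $u_0\in H^1(\mathbb R^d)$ satisfy $E<m$, and either $K(u_0)<0$ or $\|\nabla u_0\|_2>\|\nabla W\|_2$. Then the solution of (1.1) blows up in finite time in both directions; that is, its maximal interval of existence is bounded.*

**Theorem 2.** *Every solution of (1.1) defined on $[0,\infty)$ satisfies*
$$\limsup_{t\to\infty}\frac1t\int_0^t\|\nabla u(s)\|_2^2\,ds\le2(d-1)E .$$

Theorem 1 and the scattering part of [15] give the complete dichotomy.

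**Corollary 3.** *Let $\mu=1$, $\alpha=\frac4{d-1}$, and let $u_0\in H^1$ have $E<m$. The solution scatters in both time directions if $K(u_0)\ge0$, and blows up in finite time in both directions if $K(u_0)<0$.*

### Method

From [12, 19] we take the idea of a bounded virial multiplier that depends on the solution, and whose time derivative has a sign by monotonicity. Our multiplier is built differently.

In §2 we use constrained planar transport problems to construct a bounded field $b$ with $0\le Db\le\mathrm{Id}$. It satisfies $\operatorname{div}b\ge d-1-\eta$ on every ball of radius $r$ carrying mass at least $\eta r^2$. Dilating $d-1$ directions suffices, because the energy-critical power is mass-supercritical in dimension $d-1$; compare the partial virial identities of [14]. The construction was suggested by the structure theory of planar null sets [1] and by Serre's use of optimal transport for divergence-free tensors [16].

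The field $b$ is only Lipschitz, so it cannot be used in the usual virial identity. In §§3–5 we apply it to smoothed mass and momentum densities, in which each frequency is averaged over a length much larger than its wavelength. In §6 we reach the sharp threshold.

**Conventions.** We assume $u\not\equiv0$ and put $\mathcal G=1+G$. Implicit constants may depend on $d,\alpha,\mu,\|u\|_2,E$, but not on time or on the parameters $\varepsilon,\delta\in(0,1)$ introduced below. The notation $\lesssim_\varepsilon$ allows dependence on $\varepsilon$, but not on $\delta$. Exponents $c>0$ depend only on $d$. The Hardy–Littlewood maximal operator is $\mathsf M$. Since $Q\le P/(2\cdot2^*)+C\|u\|_2^2$, energy conservation gives
$$P+Q\lesssim\mathcal G.\tag{1.3}$$

## 2. The multiplier

**Proposition 4.** *Let $M_0,\eta>0$. There are $R_0<\infty$ and a rule assigning to each measure $\sigma\geq0$ on $\mathbb R^d$ of mass $M_0$ a Lipschitz map $T_\sigma:\mathbb R^d\to\mathbb R^d$ with the following properties.*

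*(i) $|x-T_\sigma x|\le R_0$, and $DT_\sigma$ is symmetric with $0\le DT_\sigma\le\mathrm{Id}$.*

*(ii) For every coupling $\pi$ of $\sigma$ and $\sigma'$ with $\int|x-x'|^2d\pi<\infty$,*
$$\int|T_\sigma x-T_{\sigma'}x'|^2\,d\pi\le\int(T_\sigma x-T_{\sigma'}x')\cdot(x-x')\,d\pi .$$

*(iii) If $\sigma(B(x_0,r))\ge\eta r^2$, then $\operatorname{div}T_\sigma\le1+\eta$ a.e. in $B(x_0,r)$.*

*Proof.* After normalizing and decreasing $\eta$, we may assume $M_0=1$. Put $\Lambda=d^3/\eta$ and $R^2=12\Lambda^2/\eta$.

**Step 1: a planar problem.** Let $\mathcal C$ be the class of convex $R$-Lipschitz functions $\psi$ on $\mathbb R^2$ with $\Delta\psi\le\Lambda$. These satisfy $0\le D^2\psi\le\Lambda$. Let $\nu$ be the uniform probability measure on the disc $\{|k|<R\}$, and set $\mathcal E(\psi)=\int\psi^*d\nu$, where $\psi^*$ is the Legendre transform. For a bounded random vector $Z$ in $\mathbb R^2$, define
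$$\Phi(Z)=\inf_{\psi\in\mathcal C}\big[\mathbb E\psi(Z)+\mathcal E(\psi)\big].$$
Call a minimizer *optimal for $Z$*. The inequality $\psi(z)+\psi^*(k)\ge k\cdot z$ gives $\Phi\ge0$. The choice $\psi(z)=\max_{|k|\le R}(k\cdot z-|k|^2/\Lambda)$ gives $\Phi<\infty$. If $\mathcal E(\psi)<\infty$, then $\psi^*$ is finite on the open disc.

We will use twice that the bound $\Delta\le\Lambda$ passes to a continuous infimum of continuous functions. This follows from the mean value inequality.

**Step 2: monotonicity.** Given $\psi_0,\psi_1\in\mathcal C$ with finite $\mathcal E$, and $0<s<1$, put
$$\psi_s(z)=\inf_{w}\big[(1-s)\psi_0(z-sw)+s\psi_1(z+(1-s)w)\big].$$
Then $\psi_s\in\mathcal C$, $\psi_s^*=(1-s)\psi_0^*+s\psi_1^*$, and
$$\psi_s((1-s)z_0+sz_1)\le(1-s)\psi_0(z_0)+s\psi_1(z_1).$$
Hence $\Phi$ is convex in $Z$. If $\psi$ is optimal for $Z$, it follows that
$$\Phi(Z')-\Phi(Z)\ge\frac{\Phi(Z)-\Phi(Z-s(Z'-Z))}s\ge\mathbb E\frac{\psi(Z)-\psi(Z-s(Z'-Z))}s .$$
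Let $s\to0$ and add the symmetric inequality. For $\psi'$ optimal for $Z'$, we obtain
$$\mathbb E\big[(\nabla\psi(Z)-\nabla\psi'(Z'))\cdot(Z-Z')\big]\ge0.\tag{2.1}$$

**Step 3: saturation.** Let $\psi$ be optimal for $Z$, and let $B$ be a disc of radius $r$. We claim that
$$\mathbb P(Z\in B)\ge\eta r^2\quad\Longrightarrow\quad\Delta\psi=\Lambda\ \text{ in }B.\tag{2.2}$$
Put $g=(\Lambda-\Delta\psi)1_B\geq0$ and $\chi=\frac1{2\pi}\log_+(4r/|\cdot|)*g$. Then $\chi\ge0$ is continuous and compactly supported, and
$$-\Delta\chi\le g,\qquad\int\chi=4r^2\|g\|_1,\qquad\chi\ge\frac{\log2}{2\pi}\|g\|_1\ \text{ on }B .$$
For $0<s<1$, let $\tilde\psi_s$ be the convex envelope of $\psi-s\chi$. It stays within bounded distance of $\psi$, so it is $R$-Lipschitz. It is an infimum of convex combinations of translates of $\psi-s\chi$, so $\Delta\tilde\psi_s\le\Lambda$. Thus $\tilde\psi_s\in\mathcal C$, and optimality gives
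$$\mathbb E\chi(Z)\le\int\frac{(\psi-s\chi)^*-\psi^*}{s}\,d\nu .$$
The integrand at $k$ lies between $0$ and $\chi(z_s)$, where $z_s$ maximizes $k\cdot z-\psi(z)+s\chi(z)$. For $\nu$-a.e. $k$, we have $z_s\to\nabla\psi^*(k)$ as $s\to0$. Therefore $\mathbb E\chi(Z)\le\int\chi(\nabla\psi^*)\,d\nu$.

Since $\nabla\psi$ is $\Lambda$-Lipschitz, the image of $\nu$ under $\nabla\psi^*$ has density at most $\Lambda^2/(\pi R^2)$. If $g\ne0$, we conclude that
$$\mathbb P(Z\in B)\le\frac{8\Lambda^2r^2}{R^2\log2}<\eta r^2 .$$
This proves (2.2).

**Step 4: compactly supported $\sigma$.** Let $\pi_p:\mathbb R^d\to\mathbb R^2$ run over the $\binom d2$ coordinate projections. For $\psi_p\in\mathcal C$, put $\psi=\sum_p\psi_p\circ\pi_p$, and minimize
$$\int\min_z\Big(\psi(z)+\tfrac12|x-z|^2\Big)d\sigma(x)+\sum_p\mathcal E(\psi_p).$$
We may normalize $\psi_p(0)=0$. A minimizer then exists by the Arzelà–Ascoli theorem and Fatou's lemma. Fix one, and let $T_\sigma=(\mathrm{Id}+\nabla\psi)^{-1}$, so that $T_\sigma x$ is the minimizing point $z$. Property (i) holds with $R_0=\binom d2R$.

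If $X$ has law $\sigma$, then each $\psi_p$ is optimal for $\pi_pT_\sigma X$. Otherwise, changing $\psi_p$ while keeping $z=T_\sigma x$ would lower the functional. Since $x-T_\sigma x=\nabla\psi(T_\sigma x)$, summing (2.1) over $p$ proves (ii).

Suppose $\sigma(B(x_0,r))\ge\eta r^2$. Each $\pi_pT_\sigma$ is $1$-Lipschitz, so (2.2) gives $\Delta\psi_p=\Lambda$ on the disc of radius $r$ about $\pi_pT_\sigma x_0$. In particular, $\psi$ is smooth on $B(T_\sigma x_0,r)$.

At a point of this ball, let $e,e'$ be orthonormal eigenvectors for the two smallest eigenvalues $\lambda_1\le\lambda_2$ of $D^2\psi$. By the Cauchy–Binet formula, one of the $2\times2$ matrices $L_p=(\pi_pe,\pi_pe')$ satisfies $(\det L_p)^2\ge\binom d2^{-1}$. As $\|L_p\|\le1$,
$$2\lambda_2\ge\operatorname{tr}(D^2\psi_p\,L_pL_p^{\mathsf T})\ge\Lambda\Big/\binom d2 .$$
Thus $\operatorname{tr}(\mathrm{Id}+D^2\psi)^{-1}\le1+d^3/\Lambda$, which is (iii).

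**Step 5: general $\sigma$.** Let $\sigma_n$ be the image of $\sigma$ under the nearest-point projection onto $\{|x|\le n\}$. Define $T_\sigma$ as the locally uniform limit of $T_{\sigma_n}$ along one fixed nonprincipal ultrafilter. This limit exists by (i) and compactness. Properties (i) and (iii) pass to the limit. So does (ii), applied to the projected couplings, because the difference of its two integrands is bounded by $C(R_0)(1+|x-x'|)$. ∎

**Lemma 5.** *Let $\sigma_t>0$, $0\le t\le t_1$, be a narrowly continuous family of densities of mass $M_0$. Let $J_t=\sigma_tv_t$, with $\|v_t\|_{L^2(\sigma_t)}$ bounded. Suppose that*
$$\partial_t\sigma+\operatorname{div}(\sigma w)=0,\qquad\int b\cdot(J_{t'}-J_t)=\int_t^{t'}\!\!\int Db:\Sigma$$
*for all bounded Lipschitz fields $b$, where $w\in L^2(\sigma\,dx\,dt)$ and $\Sigma\in L^1_{t,x}$. Put $T_t=T_{\sigma_t}$ and $b_t(x)=x-T_tx$. Then $\mathcal I(t)=\int b_t\cdot J_t$ is absolutely continuous, and for a.e. $t$,*
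$$\mathcal I'\le\int Db_t:\Sigma_t+\int (DT_t\,v)\cdot v\,\sigma+\|v\|\,\|w-v\|+\tfrac14\|w-v\|^2,$$
*where the norms are in $L^2(\sigma_t)$.*

*Proof.* Normalize $M_0=1$. The superposition principle [2, Theorem 8.2.1] provides a random absolutely continuous path $X_t$ with law $\sigma_t$ and $\dot X_t=w_t(X_t)$. Put $Z_t=T_t(X_t)$. Then
$$\begin{aligned}\mathcal I(t+s)-\mathcal I(t)={}&\int b_{t+s}\cdot(J_{t+s}-J_t)+\mathbb E\big[(T_{t+s}X_{t+s}-T_{t+s}X_t)\cdot v_t(X_t)\big]\\&-\mathbb E\big[(Z_{t+s}-Z_t)\cdot v_t(X_t)\big].\end{aligned}$$
By (ii), $\|Z_{t+s}-Z_t\|_{L^2}\le\|X_{t+s}-X_t\|_{L^2}$. This proves absolute continuity, and shows that $T_{t+s}\to T_t$ in $L^2(\sigma_t)$. Since $\sigma_t>0$, it follows that $DT_{t+s}\to DT_t$ weak-$*$ in $L^\infty$.

Take a Lebesgue point $t$ of $t\mapsto\Sigma_t\in L^1$ at which $w^s=(X_{t+s}-X_t)/s\to w_t(X_t)$ in $L^2$. Almost every $t$ has these properties. Divide by $s$ and let $s\downarrow0$.

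The first term tends to $\int Db_t:\Sigma_t$.

The second tends to $\int(DT_t\,w)\cdot v\,\sigma$. Indeed, by the Lipschitz bound we may replace $X_{t+s}$ by $X_t+sw_t(X_t)$ and approximate $w_t$ by simple functions. For simple functions the limit follows from weak-$*$ convergence and continuity of translations in $L^1$.

For the third term, put $\xi=(Z_{t+s}-Z_t)/s$. By (ii),
$$-\mathbb E[\xi\cdot v]\le-\mathbb E|\xi|^2+\mathbb E[\xi\cdot(w^s-v)]\le\tfrac14\mathbb E|w^s-v|^2 .$$
Since $\|DT_t\|\le1$, the lemma follows. ∎

## 3. Smoothed mass and momentum

Write $\rho=|u|^2$ and $j=2\operatorname{Im}(\bar u\nabla u)$, so that $\partial_t\rho+\operatorname{div}j=0$. Let $\mathcal P_y=e^{-y\sqrt{-\Delta}}$, and put $U=\mathcal P_yu$ and $\mathcal F=\mathcal P_yF$. Define
$$\Psi_f=\sqrt{2/3}\;y^{3/2}\,\nabla^2_{x,y}\mathcal P_yf,\qquad\Psi=\Psi_u .$$
Double integrals are over $(x,y)\in\mathbb R^d\times(0,\infty)$. Without a subscript, $\nabla$ and $\Delta$ act in $x$. Plancherel's theorem gives
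$$\iint|\Psi_f|^2=\|f\|_2^2,\qquad\iint|\nabla\Psi|^2=G,\qquad\iint y^{-2}|\Psi|^2=\tfrac23G.\tag{3.1}$$

### The concentration scale

Fix a smooth nondecreasing $\vartheta$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Define
$$\beta_r(x)=\frac1{\delta r^2}\int\Big\langle\frac{x-z}r\Big\rangle^{-4}\rho(z)\,dz,\qquad\lambda(x)^8=\sum_{r\in2^{\mathbb Z}}r^8\,\vartheta(\beta_r(x))^{16},$$
$$V(x)=\sup_{r>\lambda(x)}\frac1{\delta r^2}\int_{B(x,r)}|j| .$$
Only $r\le\delta^{-1/2}\|u\|_2$ contribute to the sum.

**Lemma 6.**

*(a) For all $x$ and $r>0$, $\int_{B(x,r)}\rho\lesssim\delta(r+\lambda(x))^2$.*

*(b) If $\lambda(x)>0$, there is $s\ge\lambda(x)/2$ with $\int_{B(x,s)}\rho\ge c_0\delta s^2$, where $c_0>0$ is absolute.*

*(c) $\lambda^8$ is $C^4$ in $x$ and $C^1$ in $t$. It satisfies $|\nabla^k\lambda^8|\lesssim\lambda^{8-k}$ for $1\le k\le4$, and $|\partial_t\lambda^8|\lesssim\lambda^7V$. In particular, $\lambda$ is Lipschitz in $x$ with constant $O(1)$.*

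*(d) $\iint V^2|\Psi|^2\lesssim G$.*

*Proof.* For dyadic $r>\lambda(x)$ we must have $\beta_r(x)<2$. This gives (a).

For (b), take the largest dyadic $r$ with $\beta_r(x)>1$. Then $\lambda(x)\le2r$, while $\beta_r(x)\lesssim\sup_{s\ge r}(\delta s^2)^{-1}\int_{B(x,s)}\rho$.

For (c), put $\theta_r=\vartheta(\beta_r)$. We have $|\nabla^k\beta_r|\lesssim r^{-k}\beta_r$. Together with the continuity equation and the definition of $\lambda$, this gives
$$|\nabla^k\theta_r|\lesssim r^{-k},\qquad|\partial_t\theta_r|\lesssim r^{-3}(r+\lambda)^2V,\qquad\theta_r\le\min\big(1,(\lambda/r)^{1/2}\big).$$
Summing geometric series proves the bounds. The differentiated series converge locally uniformly, since also $|\partial_t\theta_r|\lesssim\|j\|_1/(\delta r^3)$.

For (d), put $S(x)=\int_0^\infty|\Psi|^2dy$. We first show that
$$\int_{B(x,r)}S\lesssim\delta r^2\qquad\text{for }r>\lambda(x).\tag{3.2}$$
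The contribution of $u1_{B(x,2r)}$ is controlled by (3.1) and (a). For the remaining part $u'$ of $u$, part (a) gives, on $B(x,r)$,
$$|\nabla_{x,y}^2\mathcal P_yu'|\lesssim\int_{|z-x|>2r}\frac{|u(z)|\,dz}{(y+|z-x|)^{d+2}}\lesssim\sqrt\delta\,(y+r)^{-\frac{d+2}2}.$$
Squaring and integrating against $y^3dy$ proves (3.2).

Now consider the operator $g\mapsto\sup_{r>\lambda(x)}(\delta r^2)^{-1}\int_{B(x,r)}|g|\rho$. It is bounded on $L^\infty$ by (a). It maps $L^1(\rho\,dx)$ to weak $L^1(S\,dx)$ by (3.2) and Vitali's covering lemma. Interpolate, and take $g=|j|/\rho$, for which $\int g^2\rho\le4G$. ∎

### Averaging

Set
$$\ell(x,y)=\big((\varepsilon\lambda(x))^8+(y/\varepsilon)^8\big)^{1/8},\qquad q(x,y)=1+\frac{\lambda(x)}y .$$
Then $\ell\ge y/\varepsilon$ and $\ell\sim_\varepsilon qy$. By Lemma 6(c),
$$|\nabla\ell|+\ell|\nabla^2\ell|\lesssim\varepsilon,\quad|\partial_t\ell|\lesssim\varepsilon V,\quad|\partial_y\ell|\lesssim_\varepsilon q^{-1},\quad|\nabla^k_{x,y}\ell|\lesssim_\varepsilon\ell^{1-k}\quad(k\le4).$$
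Let $\kappa(Y)=c_d\langle Y\rangle^{-2d-4}$ have integral one, and let $\kappa_\ell=\ell^{-d}\kappa(\cdot/\ell)$. For a function $\zeta$ on $\mathbb R^d$, define
$$\zeta^\sharp(x,y)=\int\zeta(x+\ell Y)\kappa(Y)\,dY,\qquad\omega_\zeta(x,y)=\int|\nabla\zeta|(x+\ell Y)\,\langle Y\rangle\kappa(Y)\,dY .$$

Let $\zeta$ be bounded and Lipschitz. A derivative of order $k\ge1$ of $(x,\ell)\mapsto\kappa_\ell*\zeta(x)$ is an integral of $\nabla\zeta(x+\ell Y)$ against a kernel of size $O(\ell^{1-k}\langle Y\rangle\kappa)$. The chain rule therefore gives
$$|\nabla\zeta^\sharp-(\nabla\zeta)^\sharp|\lesssim\varepsilon\omega_\zeta,\qquad|\partial_t\zeta^\sharp|\lesssim\varepsilon V\omega_\zeta,\qquad|\nabla^2\zeta^\sharp|\lesssim\frac\varepsilon y\,\omega_\zeta,\tag{3.3}$$
$$|\Delta_{x,y}^2(y^3\zeta^\sharp)|\lesssim|\partial_y\zeta^\sharp|+\sum_{k=2}^4y^{k-1}|\nabla^k_{x,y}\zeta^\sharp|\lesssim_\varepsilon q^{-1}\omega_\zeta.\tag{3.4}$$

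For $f_1\in L^{2^*}$ and $f_2\in L^{2d/(d+2)}$, we have
$$\iint\zeta^\sharp\,\overline{\Psi_{f_1}}\cdot\Psi_{f_2}=\int\zeta^\sharp(x,0)\,\bar f_1f_2\,dx+\frac16\iint\Delta^2_{x,y}(y^3\zeta^\sharp)\,\overline{\mathcal P_yf_1}\;\mathcal P_yf_2 .\tag{3.5}$$
The left side converges absolutely by the Littlewood–Paley inequality [17, Chapter IV]. The last integral is improper in $y$; in our applications it converges absolutely.

To prove (3.5), note that harmonicity gives $\overline{\Psi_{f_1}}\cdot\Psi_{f_2}=\frac{y^3}6\Delta_{x,y}^2(\overline{\mathcal P_yf_1}\,\mathcal P_yf_2)$, and integrate by parts. Only the displayed boundary term survives, for two reasons. First, $y^k\nabla^k_{x,y}\mathcal P_yf_i\to0$ in norm as $y\to0$ when $k\ge1$, and as $y\to\infty$ when $k\ge0$. Second, $y^k|\nabla^k_{x,y}\zeta^\sharp|\lesssim_\varepsilon\min(\|\zeta\|_\infty,y\|\nabla\zeta\|_\infty)$ for $1\le k\le 3$.

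With $j_\Psi=2\operatorname{Im}(\bar\Psi\cdot\nabla\Psi)$, define
$$\sigma^0(z)=\iint\kappa_{\ell(x,y)}(z-x)|\Psi|^2,\qquad J(z)=\iint\kappa_{\ell(x,y)}(z-x)\,j_\Psi,$$
$$\sigma=\sigma^0+\varepsilon^2\rho,\qquad v=J/\sigma .$$
The density $\sigma$ is positive, with constant mass $M_0=(1+\varepsilon^2)\|u\|_2^2$. By Cauchy–Schwarz,
$$\int|v|^2\sigma\le4G,\qquad\iint\omega_\zeta^2|\Psi|^2\lesssim\int|\nabla\zeta|^2\sigma.\tag{3.6}$$

## 4. The nonlinear errors

**Lemma 7.** *For every bounded Lipschitz function $\zeta$,*
$$\int_{\{\lambda=0\}}|u|^{2^*}\lesssim\delta^c\mathcal G,\tag{4.1}$$
$$\iint q^{-1}\big(|\nabla U||\mathcal F|+|U||\nabla\mathcal F|\big)\lesssim\delta^c\mathcal G,\tag{4.2}$$
$$\iint q^{-1}\omega_\zeta|U||\mathcal F|\lesssim_\varepsilon\delta^c\,\mathcal G^{1/2}\|\nabla\zeta\|_{L^2(\sigma)}.\tag{4.3}$$

*Proof.* We use pointwise estimates in the style of Hedberg [8]. Put
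$$h=|\nabla u|+\mathsf M(\sqrt{-\Delta}\,u)+|u|+|u|^{\frac d{d-2}},\qquad H=\big(\mathsf M(h^{1+4/d})\big)^{\frac d{d+4}} .$$
Because $d\ge5$, we have $1+4/d<2$. Hence $\|H\|_2^2\lesssim\|h\|_2^2\lesssim\mathcal G$, by (1.3). Moreover, $\mathcal P_y(h^s)\le\mathsf M(h^s)\le H^s$ for $0<s\le1+4/d$, and almost everywhere
$$|u|\le h^{1-2/d},\qquad|F|\lesssim|u|h^{4/d},\qquad|\nabla F|\lesssim h^{1+4/d},\qquad|u-U(\cdot,y)|\le yh.\tag{4.4}$$
Lemma 6(a) gives
$$(\mathcal P_y\rho)^{1/2}\lesssim\sqrt\delta\,q\,y^{1-d/2}.\tag{4.5}$$

*Proof of (4.1).* Where $\lambda=0$, we have $|u|\lesssim yh+\sqrt\delta\,y^{1-d/2}$ for every $y>0$. Optimizing in $y$ gives $|u|^{2^*}\lesssim\delta^{2/(d-2)}h^2$.

*Proof of (4.2).* Introduce
$$X=y^{d/2}H(x),\qquad N=\frac{y\,\mathcal P_y|F|(x)}{qH(x)} .$$
We have $\mathcal P_y|F|\lesssim H^{1+2/d}$. By Cauchy–Schwarz, we also have $\mathcal P_y|F|\lesssim(\mathcal P_y\rho)^{1/2}H^{4/d}$. Thus
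$$N\lesssim\min\big(q^{-1}X^{2/d},\ \sqrt\delta\,X^{4/d-1}\big)\lesssim(\delta/q)^c\min(X,X^{-1})^c.\tag{4.6}$$
Furthermore $|\nabla U|\le H$, $|U|\le H^{1-2/d}$, and $|\nabla\mathcal F|\lesssim\min(H^{1+4/d},y^{-1}\mathcal P_y|F|)$. The integrand in (4.2) is therefore at most a constant times
$$\frac{H^2}y\Big(N+\min\big(X^{2/d},\sqrt\delta\,X^{2/d-1}\big)\Big).$$
Integrating first in $y$ proves (4.2).

*Proof of (4.3).* Fix $(x,y)$, and put
$$\bar y=qy=y+\lambda(x),\qquad\phi=\inf_z\sqrt{\sigma^0(z)}\,\Big\langle\frac{z-x}{\bar y}\Big\rangle^{d+2},\qquad\gamma=\min(1,\bar y^{\,d/2-1}\phi).$$
Since $\ell\sim_\varepsilon\bar y$ and $\langle Y\rangle^{d+3}\kappa(Y)$ is radially decreasing and integrable,
$$\phi\,\omega_\zeta(x,y)\lesssim_\varepsilon\Gamma_0(x),\qquad\text{where }\Gamma_0=\mathsf M(|\nabla\zeta|\sqrt\sigma).\tag{4.7}$$

Let $a(x',y')=y'^2|\nabla^2_{x,y}U(x',y')|$. Taylor's formula from $y'=\infty$ gives
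$$|U(x',y_1)|\le\int_{y_1}^\infty a(x',y')\frac{dy'}{y'} .$$
Let $\mathcal B\subset\mathbb R^{d+1}$ be the ball with center $(x',y')$ and radius $y'/2$. The mean value inequality gives $\iint_{\mathcal B}|\Psi|^2\gtrsim y'^d a(x',y')^2$. Since $\lambda$ is Lipschitz, at each $(x'',y'')\in\mathcal B$ we have $\ell\gtrsim y'$ and
$$\ell+|z-x''|\lesssim_\varepsilon(y'+\bar y+|x-x'|)\,\langle(z-x)/\bar y\rangle .$$
Insert these bounds into the definition of $\sigma^0$, using $\kappa_\ell(z)\sim\ell^{d+4}(\ell+|z|)^{-2d-4}$. We obtain
$$a(x',y')\lesssim_\varepsilon\phi\,\Big(1+\frac{\bar y+|x-x'|}{y'}\Big)^{d+2}.\tag{4.8}$$
In particular, $\phi>0$. When $y'\ge\bar y+|x-x'|$, (4.5) also gives $a(x',y')\lesssim\mathcal P_{y'}|u|(x)\lesssim y'^{\,1-d/2}$. Consequently
$$\int_{\bar y+|x-x'|}^\infty a(x',y')\frac{dy'}{y'}\lesssim_\varepsilon\int_{\bar y}^\infty\min(\phi,y'^{\,1-d/2})\frac{dy'}{y'}\lesssim\phi\log\frac2\gamma.\tag{4.9}$$

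Define $\Gamma_1(x)^2=\int_0^\infty\omega_\zeta^2|\Psi|^2dy'$. For $y\le y'\le\bar y$, we have $\omega_\zeta(x,y')\sim_\varepsilon\omega_\zeta(x,y)$. Use Cauchy–Schwarz on this range, and (4.7) and (4.9) on the range $y'\ge\bar y$. This gives
$$\omega_\zeta|U|(x,y)\lesssim_\varepsilon\Gamma_1(x)\sqrt{\log q}+\Gamma_0(x)\log\frac2\gamma.\tag{4.10}$$
By (3.6) and the maximal theorem, $\|\Gamma_0\|_2+\|\Gamma_1\|_2\lesssim\|\nabla\zeta\|_{L^2(\sigma)}$.

It remains to absorb the factor $\log(2/\gamma)$. Suppose $\gamma<1$, and put $L=\gamma^{-1/(2d+5)}$. For $|x'-x|\le L\bar y$, (4.8) and (4.9) give
$$|U(x',\bar y/L)|\lesssim_\varepsilon\phi L^{2d+4}=L^{-1}\bar y^{\,1-d/2}.$$
By (4.4), we then have $|u(x')|\lesssim_\varepsilon L^{-1}(\bar y^{\,1-d/2}+\bar y\,h(x'))$ in this ball. The complement of the ball contributes $O(L^{-1}\mathsf MF(x))$ to $\mathcal P_y|F|(x)$. Hence
$$\mathcal P_y|F|(x)\lesssim_\varepsilon L^{-1}\big(\bar y^{\,1-d/2}H^{4/d}+\bar yH^{1+4/d}+H^{1+2/d}\big),$$
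and so
$$N\lesssim_\varepsilon\gamma^{1/(2d+5)}\max(X,X^{-1}).$$
By (4.6), this also holds when $\gamma=1$. Take a geometric mean of this bound and (4.6), with small weight on this bound. After decreasing $c$,
$$N\lesssim_\varepsilon(\delta\gamma/q)^c\min(X,X^{-1})^c .$$
Together with (4.10), this bounds the integrand in (4.3) by
$$\omega_\zeta|U|\,\frac{NH}y\lesssim_\varepsilon\delta^c(\Gamma_0+\Gamma_1)H\,\frac{\min(X,X^{-1})^c}y .$$
Integrate in $y$ and apply Cauchy–Schwarz in $x$. ∎

## 5. The virial inequality

Given $\varepsilon$, choose $\delta\le\varepsilon^6$ so small that $C_\varepsilon\delta^c\le\varepsilon$ for the constants produced by (3.4) and Lemma 7. Apply Proposition 4 with $\eta=\min(\varepsilon,c_0\varepsilon^2\delta)$. At each time, put
$$A=DT_\sigma,\qquad\tau(x)=\operatorname{tr}A^\sharp(x,0)\in[0,d],\qquad\mathcal I=\int(z-T_\sigma z)\cdot J(z)\,dz,$$
$$\mathcal D=\iint\!\int\kappa_{\ell(x,y)}(z-x)\,\Big|A(z)^{1/2}\Big(\nabla-\frac i2v(z)\Big)\Psi(x,y)\Big|^2dz\,dx\,dy,$$
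$$\mathcal K=G-\mathcal D-P+\frac1d\int\tau|u|^{2^*}+\frac{d\alpha}2Q .$$

If $\lambda(x)>0$, Lemma 6(b) and Proposition 4(iii) give $\operatorname{tr}A\le1+\varepsilon$ a.e. on $B(x,\lambda(x)/2)$. Since $\ell(x,0)=\varepsilon\lambda(x)$, it follows that
$$\tau\le1+C\varepsilon\qquad\text{on }\{\lambda>0\}.\tag{5.1}$$

**Proposition 8.** *We have $|\mathcal I|\le2R_0\|u\|_2\sqrt G$. On every interval $[0,t_1]$ of existence, $\mathcal I$ is absolutely continuous and*
$$\mathcal I'\le4\mathcal K+e\quad\text{a.e.},\qquad\text{where }\int_0^{t_1}|e|\lesssim\varepsilon\int_0^{t_1}\mathcal G .$$

*Proof.* The bound on $\mathcal I$ follows from (3.1). For each $y>0$, we have $i\Psi_t+\Delta\Psi=\Psi_F$. Therefore
$$\partial_t|\Psi|^2+\operatorname{div}j_\Psi=2\operatorname{Im}(\bar\Psi\cdot\Psi_F),$$
$$\partial_t(j_\Psi)_k+4\sum_l\partial_l\operatorname{Re}(\partial_k\bar\Psi\cdot\partial_l\Psi)-\partial_k\Delta|\Psi|^2=2\operatorname{Re}(\partial_k\bar\Psi\cdot\Psi_F-\bar\Psi\cdot\partial_k\Psi_F).$$
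We test these identities against $\zeta^\sharp$ and $b^\sharp$, where $\zeta$ and $b$ are fixed, bounded and Lipschitz. The local theory gives $u,\nabla u\in L^2_tL_x^{2^*}$ and hence $F,\nabla F\in L^2_tL_x^{2d/(d+2)}$. Thus the source terms are integrable in $(t,x,y)$, and (3.5) applies for a.e. $t$.

**Mass.** Since $\operatorname{Im}(\bar uF)=0$, (3.5) gives
$$\begin{aligned}\frac d{dt}\int\zeta\sigma-\int\nabla\zeta\cdot J={}&\iint\partial_t\zeta^\sharp|\Psi|^2+\iint\big(\nabla\zeta^\sharp-(\nabla\zeta)^\sharp\big)\cdot j_\Psi\\&+\varepsilon^2\int\nabla\zeta\cdot j+\frac13\operatorname{Im}\iint\Delta_{x,y}^2(y^3\zeta^\sharp)\,\bar U\mathcal F .\end{aligned}$$
Each term on the right is $O(\varepsilon\mathcal G^{1/2}\|\nabla\zeta\|_{L^2(\sigma)})$. For the first two, use (3.3), (3.6) and Lemma 6(d). For the third, use $\sigma\ge\varepsilon^2\rho$. For the fourth, use (3.4) and (4.3).

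The Riesz representation theorem in $L^2(\sigma\,dx\,dt)$ now gives a field $w$ with
$$\partial_t\sigma+\operatorname{div}(\sigma w)=0,\qquad\int_0^{t_1}\!\!\int|w-v|^2\sigma\lesssim\varepsilon^2\int_0^{t_1}\mathcal G.\tag{5.2}$$

**Momentum.** We have $2\operatorname{Re}(F\nabla\bar u-\bar u\nabla F)=-\nabla\Pi$, where
$$\Pi=\frac{2\alpha\mu}{\alpha+2}|u|^{\alpha+2}-\frac4d|u|^{2^*}.$$
Hence (3.5) gives
$$\begin{aligned}\frac d{dt}\int b\cdot J={}&4\operatorname{Re}\iint\nabla\bar\Psi\cdot D(b^\sharp)\nabla\Psi+\int\operatorname{div}\big(b^\sharp(\cdot,0)\big)\,\Pi+\iint\partial_tb^\sharp\cdot j_\Psi\\&+\iint\nabla\operatorname{div}b^\sharp\cdot\nabla|\Psi|^2+\frac13\operatorname{Re}\iint\Delta_{x,y}^2(y^3b^\sharp)\cdot(\mathcal F\nabla\bar U-\bar U\nabla\mathcal F).\end{aligned}$$
The last three terms are $O(\varepsilon\mathcal G\|Db\|_\infty)$. This follows, respectively, from (3.3) and Lemma 6(d), from (3.3) and (3.1), and from (3.4) and (4.2). With an error of the same size, we may replace $D(b^\sharp)$ by $(Db)^\sharp$ in the first two terms. On $\{\lambda=0\}$ the Lipschitz functions $b^\sharp(\cdot,0)$ and $b$ coincide, so their derivatives agree a.e. there.

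Every term is an integral of $Db$ against an explicit kernel, and our estimates bound the absolute values of these kernels. By Fubini's theorem, the right side therefore equals $\int Db:\Sigma_t$, where $\Sigma$ is independent of $b$ and $\|\Sigma_t\|_1\lesssim\mathcal G$.

**Conclusion.** Apply Lemma 5, with $Db_t=\mathrm{Id}-A$. By (5.2) and (3.6),
$$\mathcal I'\le4G-4\operatorname{Re}\iint\nabla\bar\Psi\cdot A^\sharp\nabla\Psi+\int Av\cdot v\,\sigma+\int(d-\tau)\Pi+e,$$
with $e$ as in the statement. Expanding the square in $\mathcal D$, and using $J=\sigma v$ and $\sigma^0\le\sigma$, gives
$$0\le\mathcal D\le\operatorname{Re}\iint\nabla\bar\Psi\cdot A^\sharp\nabla\Psi-\frac14\int Av\cdot v\,\sigma\le G .$$
Finally, $\int(d-\tau)\Pi\le2d\alpha Q-4P+\frac4d\int\tau|u|^{2^*}$. ∎

We need one elementary fact.

**Lemma 9.** *Let $G\ge0$ be continuous on $[0,\infty)$, and suppose that $\int_0^tG\le kt+C(1+\sqrt{G(t)})$ for all $t$, where $k\in\mathbb R$. Then $Y(t)=\int_0^tG-kt$ is bounded above.*

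*Proof.* Once $Y$ exceeds a sufficiently large constant, the hypothesis gives $Y'\ge Y^2/(2C^2)$. This forces $Y$ to become infinite in finite time. ∎

**Proof of Theorem 2.** We have $\frac{d\alpha}2\le\frac{2d}{d-1}\le\frac{2(d-1)}{d-2}$. By (5.1) and (4.1),
$$\mathcal K\le G-\frac{d-1}dP+\frac{d\alpha}2Q+C\varepsilon\mathcal G\le\frac{2(d-1)E-G}{d-2}+C\varepsilon\mathcal G.\tag{5.3}$$
Proposition 8 now yields
$$(1-C\varepsilon)\int_0^tG\le\big(2(d-1)E+C\varepsilon\big)t+C_\varepsilon\big(1+\sqrt{G(t)}\big).$$
Apply Lemma 9, divide by $t$, and let $t\to\infty$ and then $\varepsilon\to0$. ∎

## 6. The sharp threshold

**Lemma 10.** *Suppose $E<m$, and let $G_0<\infty$. If $\varepsilon$ is sufficiently small, then $\mathcal K(t)\le-(m-E)$ whenever $dm\le G(t)\le G_0$.*

*Proof.* Take any $\varepsilon_n\to0$ and any times $t_n$ with $dm\le G(t_n)\le G_0$. Put $u_n=u(t_n)$. Pass to a subsequence along which $G,P,Q,\mathcal D$ converge, and denote the limits by the same letters. It suffices to show that, along a further subsequence,
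$$\lim\mathcal K\le-\frac{2d}{d-1}(m-E).\tag{6.1}$$

**Step 1: profiles.** We use Gérard's profile decomposition [7]. Along a subsequence there are at most countably many nonzero $\varphi_k\in\dot H^1$, with centers $x_{k,n}$ and scales $r_{k,n}$, such that:

- $r_{k,n}^{d/2-1}u_n(x_{k,n}+r_{k,n}\,\cdot)\rightharpoonup\varphi_k$ in $\dot H^1$, and $\sum_k\|\nabla\varphi_k\|_2^2\le G$;
- $|\log(r_{k,n}/r_{l,n})|+|x_{k,n}-x_{l,n}|/r_{k,n}\to\infty$ for $k\ne l$;
- $\lim_{k_0\to\infty}\limsup_n\|u_n-\sum_{k\le k_0}\varphi_{k,n}\|_{2^*}=0$, where $\varphi_{k,n}=r_{k,n}^{1-d/2}\varphi_k((\cdot-x_{k,n})/r_{k,n})$.

By orthogonality, $|u_n|^{2^*}-\sum_{k\le k_0}|\varphi_{k,n}|^{2^*}$ tends to zero in $L^1$ in the same sense. In particular, $P=\sum_kP_k$, where $P_k=\int|\varphi_k|^{2^*}$.

Fix $k$ and drop it from the centers and scales. Some ball $B(x_n,Cr_n)$ carries mass at least a fixed multiple of $r_n^2$. By Lemma 6(a) and $\delta_n\le\varepsilon_n^6$, the length $\ell_n=\varepsilon_n\lambda_n(x_n)$ satisfies $\ell_n\gtrsim_k r_n\varepsilon_n^{-2}$ for large $n$. Since $\lambda_n$ is uniformly Lipschitz, it follows that
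$$\frac{\kappa_{\ell(x,y)}(z-x)}{\kappa_{\ell_n}(z-x_n)}\longrightarrow1\tag{6.2}$$
uniformly for $z\in\mathbb R^d$, $|x-x_n|\le Lr_n$ and $0\le y\le Lr_n$, for each fixed $L$.

Along a subsequence, the matrices $A_{k,n}=A^\sharp(x_n,0)$ converge to some $A_k\ge0$. By (5.1), $\tau_k=\operatorname{tr}A_k\le1$. By (6.2),
$$\int\tau|u_n|^{2^*}\longrightarrow\sum_k\tau_kP_k.\tag{6.3}$$

**Step 2: a lower bound for $\mathcal D$.** We claim that
$$\mathcal D\ge\sum_k\int A_k\nabla|\varphi_k|\cdot\nabla|\varphi_k|.\tag{6.4}$$
For $L\geq2$, let $\Omega_L=\{|x|\le L,\ L^{-1}\le y\le L\}$. Any finitely many of the boxes $\Omega_{k,n}=(x_{k,n},0)+r_{k,n}\Omega_L$ are disjoint for large $n$.

For a constant matrix $B\ge0$, the integral $\iint_{\Omega_{k,n}}|B^{1/2}(\nabla-i\xi)\Psi|^2$ is minimized over $\xi\in\mathbb R^d$ at
$$\xi=\frac{\iint_{\Omega_{k,n}}j_\Psi}{2\iint_{\Omega_{k,n}}|\Psi|^2},$$
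which does not depend on $B$. Apply this with $B=A(z)$ for each $z$, and use (6.2). The contribution of $\Omega_{k,n}$ to $\mathcal D$ is then at least
$$(1-o(1))\min_\xi\iint_{\Omega_{k,n}}|A_{k,n}^{1/2}(\nabla-i\xi)\Psi|^2 .$$
The rescaled harmonic extensions converge smoothly on $\Omega_L$. Hence this expression tends to
$$\iint_{\Omega_L}|A_k^{1/2}(\nabla-i\xi_L)\Psi_{\varphi_k}|^2,\qquad\text{where }|\xi_L|^2\le\frac{\|\nabla\varphi_k\|_2^2}{\iint_{\Omega_L}|\Psi_{\varphi_k}|^2}.$$
The vectors $\xi_L$ stay bounded as $L\to\infty$. Pass to a subsequence with $\xi_L\to\xi$. By Fatou's lemma and Plancherel's theorem, the lower limit is at least $\|A_k^{1/2}(\nabla-i\xi)\varphi_k\|_2^2$. The diamagnetic inequality now gives (6.4).

**Step 3: an anisotropic Sobolev inequality.** Put
$$g=\frac G{dm}\ge1,\qquad p=\frac P{dm},\qquad g_*=\frac2d+\frac{d-2}d\,p .$$
Then $dm(g-g_*)=2(E-Q-m)<0$, so $p>1$. Let $\theta=\frac1{dP}\sum_k\tau_kP_k\in[0,\frac1d]$.

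For $s\ge1$, we have
$$\det(\mathrm{Id}+(s-1)A_k)\ge1+(s-1)\tau_k\ge s^{\tau_k}.$$
Apply (1.2) to each $|\varphi_k|$ after a linear change of variables. With (6.4), subadditivity of $x\mapsto x^{1-2/d}$, and Jensen's inequality, this gives
$$\frac{G+(s-1)\mathcal D}{(dm)^{2/d}}\ge\sum_ks^{\tau_k/d}P_k^{1-2/d}\ge\Big(\sum_ks^{\frac{\tau_k}{d-2}}P_k\Big)^{1-2/d}\ge s^\theta P^{1-2/d}.\tag{6.5}$$

**Step 4: the choice of $s$.** There is $s\in(1,d]$ such that
$$sg_*\le(s-1)(1-\theta)p+s^\theta p^{1-2/d}.\tag{6.6}$$

If $p\le d^{d\theta/2}$, then $\theta>0$, and we take $s=p^{2/(d\theta)}$. Inequality (6.6) becomes
$$1\le\Big(1-\frac{d\theta}2\Big)p+\frac{d\theta}2\,p^{1-\frac2{d\theta}},$$
which is the weighted arithmetic–geometric mean inequality.

If $p>d^{d\theta/2}$, we take $s=d$. Inequality (6.6) becomes
$$2\le(1-(d-1)\theta)\,p+d^\theta p^{1-2/d}.$$
The right side increases with $p$. The inequality holds at $p=d^{d\theta/2}$, by the first case if $\theta>0$ and trivially if $\theta=0$.

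Combining (6.5) and (6.6), and using $g<g_*$, we get
$$g-(1-\theta)p-\frac{\mathcal D}{dm}\le\frac s{s-1}(g-g_*)\le\frac d{d-1}(g-g_*).$$
By (6.3), it follows that
$$\lim\mathcal K\le\frac{2d}{d-1}(E-Q-m)+\frac{d\alpha}2Q .$$
Since $\alpha\le\frac4{d-1}$, this proves (6.1). ∎

**Proof of Theorem 1.** If $K(u_0)<0$, then $P>G$ at time zero, and (1.2) gives $G(0)>dm$. Thus $G(0)>dm$ under either hypothesis. By (1.2), the equality $G(t)=dm$ would imply $E\ge m$. Hence $G(t)>dm$ throughout the lifespan, and $\mathcal G\lesssim G$.

Suppose that $u$ exists on $[0,\infty)$. Take $G_0=4(d-1)m$. Use (5.3) when $G\ge G_0$, and Lemma 10 when $G\le G_0$. For all sufficiently small $\varepsilon$, we obtain $\mathcal K\le-c_1G$, with $c_1>0$ independent of $\varepsilon$.

Fix such an $\varepsilon$, small enough to absorb the error in Proposition 8. Then
$$c_1\int_0^tG\le\mathcal I(0)-\mathcal I(t)\le C\big(1+\sqrt{G(t)}\big)\qquad\text{for all }t\ge0 .$$
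Lemma 9 gives $\int_0^\infty G<\infty$, which contradicts $G>dm$. So the forward lifespan is finite. The same argument applied to $\overline{u(-t)}$ shows that the backward lifespan is finite. ∎
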